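# Logarithmically smooth sandpiles: the Edwards–Wilkinson equation with height-dependent flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional Edwards–Wilkinson equation with flow has the smoothing exponents $\alpha=\beta=0$, $z=1$ once the flow velocity contains a term proportional to the height, however small. The squared width grows as $A\ln t$, with an amplitude that we identify and that does not depend on the diffusion constant. The heights converge in law to logarithmically correlated Gaussian variables. The spatial roughness is controlled uniformly in time.

---

Biswas, Majumdar, Mehta and Bhattacharjee [1] modelled the smoothing of a sandpile by adding a flow term $c\nabla h$ to the Edwards–Wilkinson (EW) equation [2]. They read the exponents $\alpha=\beta=0$, $z=1$ off the frequency-dependent structure factor. A constant flow only translates the profile, however, so the surface at any instant is exactly as rough as an EW surface [1,3]. With fixed boundaries the flow lowers $\alpha$, but only to $1/4$ [4].

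If the velocity varies linearly with the height, one obtains the Burgers equation with non-conserved noise, which is the one-dimensional running sandpile of Hwa and Kardar [5]. Renormalisation-group arguments predict the same three exponents, now for the instantaneous surface [5,6]. One-loop calculations and simulations by Rodríguez-Fernández and Cuerno also indicate a logarithmic variance and Gaussian statistics [7].

To our knowledge these predictions have not been proved. The solution was constructed in [8], but the long-time theory on the line [9] needs the force to be the gradient of a stationary potential, which white noise is not. The closest results concern optimal curves in a Brownian potential [10–12], following [13]. They give the optimal action and bounds on the curve at zero temperature. The sandpile height is a finer quantity: the slope of such a curve at a prescribed endpoint, at positive temperature.

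Here we prove the predictions and identify the amplitude. Section I gives the equations, Section II the results and their proofs, and Section III a discussion. Technical estimates are in the appendices.

## I. Introduction: the equations

The height $h$ of the fixed grains and the density $\rho$ of the mobile grains obey

$$\partial_t h=D\nabla^2h+(c+\lambda h)\nabla h+\eta ,\tag{1}$$

$$\partial_t \rho=D\nabla^2\rho-(c+\lambda h)\nabla h+\tfrac12\lambda'\,\nabla(h+\rho)^2 \tag{2}$$

on the whole line, with $D>0$ and $h=\rho=0$ at $t=0$. The noise is Gaussian, with $\langle\eta(x,t)\eta(x',t')\rangle=\Delta^2\delta(x-x')\delta(t-t')$. The last term of (2) is a current of mobile grains that depends on the total height. For $\lambda=\lambda'=0$ these are the equations of [1] with equal diffusion constants. For $\lambda\ne0$ we use the Cole–Hopf solution of [8], recalled in (6) below.

We define the exponents through the equal-time quantities

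$$W^2(t)=\langle h(0,t)^2\rangle,\qquad S(x,t)=\langle[h(x,t)-h(0,t)]^2\rangle .$$

Thus $W^2\sim t^{2\beta}$, while $S\sim|x|^{2\alpha}$ until it levels off at $|x|\sim t^{1/z}$. For $\lambda=0$ and every $c$, one has $W^2=\Delta^2\sqrt{t/2\pi D}$ and $S(x,\infty)=\Delta^2|x|/2D$.

One universal constant enters the results. For a standard white noise $\xi$ on the plane and a path $r\mapsto\gamma_r$, put

$$\Psi(\gamma)=\int dr\int_0^{\gamma_r}\xi(r,w)\,dw,\qquad \mathcal D(\gamma)=\tfrac12\int\dot\gamma_r^2\,dr .\tag{3}$$

Let $N$ be a power of two. Consider the continuous paths on $[0,N]$ that vanish at both ends and are linear between integers. Otto and Palmieri [11, Theorem 1] proved that, for a constant $a^*\in(0,\infty)$,

$$\big\langle\max_\gamma(\Psi-\mathcal D)\big\rangle=N\,[a^*\ln N+O(1)].\tag{4}$$

## II. Analytical results

Let $\lambda\neq0$ and define

$$x_0=\frac{2D}{|\lambda\Delta|^{2/3}},\qquad t_0=\frac{2D}{|\lambda\Delta|^{4/3}},\qquad A=2a^*\Big(\frac{\Delta^2}{|\lambda|}\Big)^{2/3}.\tag{5}$$

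We write $O(n^{\theta+})$ for a quantity bounded by $C_\epsilon n^{\theta+\epsilon}$ for every $\epsilon>0$. The Wasserstein distance $d_W$ between two laws is the least $L^1$ distance between variables with those laws.

**Theorem.** *Let $n=\ln(t/t_0)\ge1$.*

**(a) Width.** $W^2(t)=An+O(n^{1/2+})$.

**(b) Roughness.** *If $m=\ln\min(|x|/x_0,\,t/t_0)\geq1$, then uniformly in $x$ and $t$,*
$$S(x,t)=2Am+O(m^{1/2+}).$$

**(c) Time correlations.** *For $t_0\le\tau\le t/2$,*
$$\langle[h(0,t)-h(0,t-\tau)]^2\rangle=2A\ln(\tau/t_0)+O(n^{1/2+}).$$

**(d) Gaussian statistics.** *The distance $d_W$ from $h(0,t)/\sqrt{An}$ to a standard normal variable is $O(n^{-1/6+})$, and all moments converge. The same holds for $[h(x,t)-h(0,t)]/\sqrt{2Am}$, with $m$ in place of $n$.*

**(e) Joint laws.** *Let $t\to\infty$, and let finitely many points $x_i=x_i(t)$ satisfy $\ln(1+|x_i-x_j|/x_0)/n\to d_{ij}\in[0,\infty]$. Then the vector $h(x_i,t)/\sqrt{An}$ converges in law to a centred Gaussian vector with covariance $(1-d_{ij})_+$.*

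Parts (a) and (b) give $\beta=0$ and $\alpha=0$. Parts (b), (c) and (e) give $z=1$.

### A. Analysis of the decoupled equation

The idea of the proof is that noise older than $s$ acts on a region of size $s$ almost as a constant shift of the height. Galilean invariance removes this shift, so the contributions of different scales are almost independent.

#### 1. Polymer representation

In the units of Appendix C, equation (1) becomes $\partial_Tu=\frac12\nabla^2u+u\nabla u+\xi$, and $A=2a^*$. We count time $r$ backwards from the moment of observation, so that the pile is flat at $r=T\ge1$.

Let $p_r$ be the heat kernel of variance $r$, and let $E_{x\to y}$ average over Brownian bridges. Define

$$e^{F_{a,b}(x,y)}=p_{b-a}(y-x)\,E_{x\to y}\,e^{\Psi(\gamma|_{[a,b]})},\qquad e^{\phi^T(x)}=\int e^{F_{0,T}(x,y)}dy .\tag{6}$$

The height is $u^T(x)=\partial_x\phi^T(x)$. We also use $U_s(x,y)=\partial_xF_{0,s}(x,y)$.

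Weighting a Brownian bridge by $e^\Psi$ gives the *pinned polymer*. Weighting a Brownian motion up to time $T$ gives the *free polymer*, which we hold fixed after time $T$. Given the noise, both are Markov processes. We use the following notation.

- $\mu$ is the polymer law given the noise, and an overbar is its mean. The polymer pinned at $(0,0)$ and $(s,y)$ has law $\mu_{0\to y}$. The free polymer started at $(s,y)$ has law $\mu_{s,y}$.
- $\mathbb P$, $\mathbb E$ and $\|\cdot\|_p$ refer to noise and polymer together. Bounds stated in $L^p$ hold for every finite $p$, with constants depending on $p$.
- Unless stated otherwise, $X$ is the free polymer from $(0,0)$, and $v_r=X_r/r$.
- $\mathcal G_s$ is the $\sigma$-field of the noise at times $r\geq s$.
- $n=\max(1,\ln T)$ and $m=\max(1,\ln s)$.

*Shear.* The noise $\tilde\xi(r,w)=\xi(r,w+a+vr)$ is again white, and $\tilde\Psi(\gamma)-\Psi(\gamma+a+vr)$ does not depend on $\gamma$. Hence pinned polymers are covariant under shears, free polymers are covariant under translations, and

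$$U_s(x+a,\,y+a+vs)=v+\tilde U_s(x,y).\tag{7}$$

Together with reflection symmetry this gives $\mathbb Eu^T=0$ and $\mathbb EU_s(x,y)=(y-x)/s$.

*Order.* For $x<x'$ and $y<y'$, the Karlin–McGregor inequality [14] reads

$$F(x,y)+F(x',y')\ge F(x,y')+F(x',y).\tag{8}$$

It holds when $\xi$ is projected on finitely many smooth, compactly supported modes, and it passes to the limit. Therefore $U_s(x,y)$ is nondecreasing in $y$, and the law of $X_r$ is stochastically nondecreasing in any prescribed endpoint.

Appendix A constructs the derivatives and shows that, for $1\le s\le T$,

$$u^T(x)=\overline{U_s(x,X^x_s)},\tag{9}$$

where $X^x$ is the free polymer from $(0,x)$. Appendices A and B also prove the following estimates, in which $s\geq1$ and $I$ is any interval of length $s$:

$$\mathbb E\sup_{y\in I}\mu_{0\to y}\big(|X_r-ry/s|>Ks\big)\le Ce^{-K/C}\qquad(0<r\le s),\tag{10}$$

$$\mathbb P(|X_r|>KT)\le Ce^{-K/C}\qquad(r>0),\tag{11}$$

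$$\|U_s(0,0)\|_p\le C_p\,m^2,\tag{12}$$

$$\frac1T\int_T^{2T}W^2(T')\,dT'=A\ln T+O(\sqrt n).\tag{13}$$

Our approximations will be small in $L^1$. They give information on second moments through

$$|\mathbb E fg|\le\|f\|_1^{1-2/p}\,\|f\|_2^{2/p}\,\|g\|_p\qquad(p\ge2).\tag{14}$$

Suppose that all $L^p$ norms of $f$ and $g$ are $O(n^{1/2+})$ and that $\|f\|_1=O(n^{\theta+})$. Taking $p$ large gives $\mathbb Efg=O(n^{\theta+1/2+})$.

#### 2. The slope changes slowly with the scale

**Lemma 1.** *For $1\le s\le r$, uniformly in $T$, $\ \|v_r-v_s\|_p\le C_p\ln(2r/s)$.*

*Proof.* Let $q(s,K)$ be the supremum of $\mathbb P(|v_r-v_s|>K)$ over $r\in[s/2,s]$. By summing over dyadic scales, it suffices to prove $q(s,K)\le Ce^{-K/C}$ for $s,K\ge1$. For $s>T$ this follows from (11).

Let $s\le T$ and condition on $X_s=y$. The earlier and later parts of the polymer are then independent, and their laws depend on disjoint parts of the noise. By (10),

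$$\mathbb P\big(|v_r-v_s|>K,\ |v_{2s}-v_s|\le2K\big)\le Ce^{-K/C}\sum_{j\in\mathbb Z}\mathbb E\sup_{js\le y\le(j+1)s}\mu_{s,y}\big(|X_{2s}-2y|\le4Ks\big).$$

By order, the $j$-th supremum is at most

$$\mu_{s,(j+1)s}\big(X_{2s}\ge(2j-4K)s\big)-\mu_{s,js}\big(X_{2s}>(2j+2+4K)s\big).$$

After averaging over the noise, the law of $Y=(X_{2s}-y)/s$ under $\mu_{s,y}$ does not depend on $y$. The last display therefore has mean $\mathbb P(j-1-4K\le Y\le j+2+4K)$. These probabilities sum to at most $8K+4$, so

$$q(s,K)\le q(2s,2K)+CKe^{-K/C}.$$

Iterating until the scale exceeds $T$ proves the claim. ∎

#### 3. The older noise determines the slope

**Lemma 2.** *Let $1\le s\le T$ and $\hat v=\mathbb E[v_s\,|\,\mathcal G_s]$. For $|x|\le s$, $\ \|X^x_s/s-\hat v\|_p\le C_p$.*

*Proof.* Let $y=X^x_s$. Let $y'$ be the position at time $s$ of a second polymer from $(0,0)$, for which the noise on $[0,s]$ has been resampled. Given $\mathcal G_s$, the two positions are independent. By Jensen's inequality it suffices to bound the moments of $(y-y')/s$.

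Let $Q_r(w)$ be the mean of $X_r$ under $\mu_{s,w}$. It is nondecreasing in $w$, and the fields $Q_r(w)-w$ are jointly stationary in $w$. Fix $K\ge1$ and put $R=se^{\sqrt K}$. Call a point $w$ *good* if

$$|Q_r(w)/r-w/s|\le K/4\qquad\text{for } r=2s \text{ and } r=R .$$

The Markov property, Jensen's inequality and Lemma 1 give $\|Q_r(y)/r-y/s\|_p\le C_p\ln(2r/s)$. The starting point $x$ contributes at most $1$ here. The same bound holds for $y'$. So both points are good outside an event of probability $C_pK^{-p/2}$.

Suppose both are good and $Ks\le|y-y'|\le2Ks$. Some point $a\in Ks\mathbb Z$ lies between them, and the monotonicity of $Q$ gives

$$Q_R(a+2Ks)-Q_R(a-2Ks)\ge KR/2,\qquad |Q_{2s}(a)-2a|\le5Ks .$$

Call the first event $E_a$. We sum over $a$ and translate each term to the origin, as in the mass-transport principle. The probability that such an $a$ exists is at most

$$\sum_{a\in Ks\mathbb Z}\mathbb P\big(E_0,\ |Q_{2s}(0)-a|\le5Ks\big)\le11\,\mathbb P(E_0).$$

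The increment in $E_0$ is nonnegative and has mean $4Ks$, so $\mathbb P(E_0)\le8s/R$. Altogether,

$$\mathbb P\big(K\le|y-y'|/s\le2K\big)\le C_pK^{-p/2}+88e^{-\sqrt K}$$

for every $p$. Summing over dyadic $K$ bounds all moments. ∎

#### 4. Splitting the height

Put $M_{s,T}=\mathbb E[u^T(0)\,|\,\mathcal G_s]$. This is a martingale as $s$ decreases, and it vanishes for $s\ge T$.

**Lemma 3.** *Let $1\le s\le T$. There is a copy $\tilde u^s$ of the field $u^s$, independent of $\mathcal G_s$, such that for $|x|\le s$*

$$\|u^T(x)-M_{s,T}-\tilde u^s(x)\|_1=O(m^{0+}).\tag{15}$$

*Moreover,*

$$\|u^T(0)-u^s(0)\|_1\le\|M_{s,T}\|_1+O(m^{0+}),\tag{16}$$

$$\|M_{s,T}-v_s\|_p=O(m^{0+}),\qquad\|M_{s,T}\|_p=\sqrt{\ln(2T/s)}\;O(n^{0+}),\tag{17}$$

$$\|u^T(0)\|_p=O(n^{1/2+}),\qquad\|u^T(x)-u^T(0)\|_p=O(m^{1/2+}).\tag{18}$$

*Proof.* Let $V=\lfloor\hat v\rfloor$ and $\zeta=|(X^x_s-x)/s-V|$. By Lemma 2, all moments of $\zeta$ are bounded. For integers $k\geq1$ define

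$$I_k=U_s(x,x+(V+k)s)-U_s(x,x+(V-k)s)\ \ge0 .$$

The field $U_s$ is independent of $\mathcal G_s$. So (7) and (12) give $\mathbb E[I_k|\mathcal G_s]=2k$ and $\|I_k\|_p\le C_pkm^2$. By (9) and order,

$$|u^T(x)-U_s(x,x+Vs)|\le I_K+\sum_{k\ge K}I_{k+1}\,\mu(\zeta>k).\tag{19}$$

Take $K=\lceil m^\epsilon\rceil$. By the Cauchy–Schwarz inequality, the sum has $L^p$ norm at most

$$C_p\,m^2\sum_{k\ge K}k\,\mathbb P(\zeta>k)^{1/2p}\le C_{p,\epsilon},$$

because the tail of $\zeta$ decays faster than any power. Hence

$$\big\|\,\mathbb E\big[\,|u^T(x)-U_s(x,x+Vs)|\ \big|\ \mathcal G_s\big]\,\big\|_p=O(m^{0+}).\tag{20}$$

Since $\mathbb E[U_s(0,Vs)|\mathcal G_s]=V$, we obtain $\|M_{s,T}-V\|_p=O(m^{0+})$. With Lemma 2 this is the first bound in (17).

When $T=s$, symmetry gives $V=0$, and (20) gives

$$\|u^s(x)-U_s(x,x)\|_1=O(m^{0+}).\tag{21}$$

For general $T$, the noise $\tilde\xi(r,w)=\xi(r,w+Vr)$, $0\le r\le s$, is white and independent of $\mathcal G_s$. By (7), $U_s(x,x+Vs)=V+\tilde U_s(x,x)$. Combining (20) with (21) for $\tilde\xi$ proves (15).

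The difference $U_s(0,Vs)-U_s(0,0)$ has the sign of $V$ and conditional mean $V$. Its $L^1$ norm is therefore $\|V\|_1$. With (20) and (21) this proves (16).

Next, $\|M_{s,T}-M_{2s,T}\|_p=O(m^{0+})$ by Lemma 1 and the first bound in (17), using (11) if $2s>T$. Burkholder's inequality for martingale differences states that $\|\sum d_j\|_p^2\le C_p\sum\|d_j\|_p^2$ for $p\ge2$. Applied to the dyadic scales above $s$, it gives the second bound in (17).

At $s=1$, (19) and (12) give $\|u^T(0)-M_{1,T}\|_p\le C_p$. Burkholder's inequality on the dyadic scales between $1$ and $s$, with (17) and Lemma 1, now gives

$$\|u^T(0)-v_s\|_p=O(m^{1/2+}).$$

For $s=T$, this and (11) give the first bound in (18). By translation, the same estimate holds for $u^T(x)-(X^x_s-x)/s$. Lemma 2 then gives the second bound. ∎

#### 5. Locality

**Lemma 4.** *Let $\pi_R$ be the conditional expectation of $u^T(0)$ given the noise in the strip $|w|<R$. If $1\le s\le T$ and $R\ge sm^2$, then*

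$$\|u^T(0)-\pi_R\|_1\le2\|M_{s,T}\|_2+O(m^{0+}).$$

*In particular, $\|u^T(0)-\pi_{T/2}\|_1=O(n^{0+})$.*

*Proof.* Let $f=\phi^s(1)-\phi^s(0)=\int_0^1u^s(x)\,dx$. By (18) at scale $1$, $\|f-u^s(0)\|_2\le C$. In terms of polymers of length $s$,

$$\frac{\delta f}{\delta\xi(r,w)}=\mu_{0,1}(X_r>w)-\mu_{0,0}(X_r>w).$$

This lies in $[0,1]$ and has mean $\mathbb P(w-1<X_r\le w)$. Apply the Gaussian Poincaré inequality to the noise outside the strip, and use (11):

$$\mathbb E\big(f-\mathbb E[f\,|\,\text{strip}]\big)^2\le\int_0^s\mathbb P(|X_r|>R-1)\,dr\le Cse^{-R/Cs}\le C .$$

Conditional expectation contracts $L^1$, so (16) gives the first claim. For the second, take $s=T/2n^2$ and use (17). Bounded values of $T$ are covered by (18). ∎

#### 6. Proof of the theorem

**(a)** In (15), the variables $M_{s,T}$ and $\tilde u^s(0)$ are independent and centred. By (14),

$$W^2(T)=\mathbb EM_{s,T}^2+W^2(s)+O(n^{1/2+}).\tag{22}$$

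With (17), this shows that $W^2(T')=W^2(T)+O(n^{1/2+})$ for $T\le T'\le2T$. Now (13) gives (a). Substituting back into (22),

$$\mathbb EM_{s,T}^2=A\ln(T/s)+O(n^{1/2+}).\tag{23}$$

**(d), for the height.** Let $k=\lceil n^{1/3}\rceil$ and $s_i=T^{i/k}$. Let $Y_1,\dots,Y_k$ be independent, with $Y_i$ distributed as $M_{s_{i-1},s_i}$, and put $\Sigma=\sum Y_i$. Applying (15) $k$ times gives

$$d_W(u^T(0),\Sigma)=O(n^{1/3+}).$$

By (17), $\|Y_i\|_p=O(n^{1/3+})$, and so $\|\Sigma\|_p=O(n^{1/2+})$. Then (14) and (a) give $\sigma^2:=\mathbb E\Sigma^2=An+O(n^{5/6+})$.

The $L^1$ Berry–Esseen inequality for independent centred summands [15] gives

$$d_W\big(\Sigma,\mathcal N(0,\sigma^2)\big)\le\sigma^{-2}\sum_i\mathbb E|Y_i|^3=O(n^{1/3+}).$$

Also $|\sigma-\sqrt{An}|=O(n^{1/3+})$. Dividing by $\sqrt{An}$ gives the stated rate. In an optimal coupling, interpolation with (18) makes the error $o(\sqrt n)$ in every $L^p$, so all moments converge.

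**(b), and (d) for differences.** Let $s=\min(|x|,T)$. If $|x|\le T$, then (15) replaces $u^T(x)-u^T(0)$ by $\tilde u^s(x)-\tilde u^s(0)$. The term $M_{s,T}$ cancels, which is why the estimate is uniform in $T$. If $|x|>T$, simply put $\tilde u^s=u^T$.

The strips of half-width $s/2$ about $0$ and $x$ are disjoint. By Lemma 4, $u^T(x)-u^T(0)$ is therefore within $O(m^{0+})$ in $L^1$ of a difference of two independent centred variables. Each of these is within $O(m^{0+})$ of a copy of $u^s(0)$. By (18), all the variables involved have $L^p$ norms $O(m^{1/2+})$. Both claims follow from (14) and the results for $u^s(0)$.

**(c)** Put $b=ct_0/x_0$, and assume $n\ge|b|$, since bounded $n$ is covered by (18). The earlier height $u'$ is the height at $(r,w)=(\tau,-b\tau)$. It is $\mathcal G_\tau$-measurable, and $M'=\mathbb E[u'|\mathcal G_{2\tau}]$ is a copy of $M_{\tau,T-\tau}$.

Let $L=n\tau$, and let $Q(w)$ be the mean of $X_{\tau+L}$ under $\mu_{\tau,w}$. Lemma 1 and (17), applied to the polymers from $(0,0)$ and $(\tau,-b\tau)$, give

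$$\big\|\overline{Q(X_\tau)}/L-M_{\tau,T}\big\|_1+\big\|Q(-b\tau)/L-M'\big\|_1=O(n^{0+}).$$

On the event $|X_\tau|\le L$, order gives $|Q(X_\tau)-Q(-b\tau)|\le Q(L)-Q(-L)$, and the right side has mean $2L$. By (17), the probability of the complement decays faster than any power of $n$. Its contribution is negligible, because both values of $Q$ have $L^2$ norm $O(nL)$.

Hence $\|M_{\tau,T}-M'\|_1=O(n^{0+})$. By (14) and (23),

$$\mathbb E[u^T(0)u']=\mathbb E[M_{\tau,T}u']=\mathbb E[M'^2]+O(n^{1/2+})=A\ln(T/\tau)+O(n^{1/2+}).$$

Together with (a), this is (c).

**(e)** We prove a more general statement by induction on the number of points. Let $N\to\infty$, $(\ln T)/N\to\theta<\infty$ and $\ln(1+|x_i-x_j|)/N\to d_{ij}$. We claim that $u^T(x_i)/\sqrt{AN}$ has a Gaussian limit with covariance $(\theta-d_{ij})_+$. The case $\theta=0$ follows from (a), and the case of one point from (d). Note that $d_{ik}\le\max(d_{ij},d_{jk})$, and put $d=\max d_{ij}$.

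Suppose first that $d\ge\theta>0$. The relation $d_{ij}<\theta$ is an equivalence relation with at least two classes. Let $2R$ be the minimum of $T$ and the distances between points of different classes, and put $s=R/n^2$. Then $\ln(T/s)=o(N)$. By Lemma 4 and (23), each height is within $o(\sqrt N)$ in $L^1$ of a function of the noise within distance $R$ of its point. Different classes are thus asymptotically independent, and the induction hypothesis applies to each.

Suppose now that $d<\theta$. Translate $x_1$ to $0$ and apply (15) with $s=1+\max|x_i|$, so that $(\ln s)/N\to d$. By the cases already treated, $\tilde u^s(x_i)/\sqrt{AN}$ has a Gaussian limit with covariance $d-d_{ij}$. Dividing characteristic functions in (15) at $x=0$ shows that the independent term $M_{s,T}/\sqrt{AN}$ tends to $\mathcal N(0,\theta-d)$. The two covariances add up to $\theta-d_{ij}$. ∎

### B. The coupled equations

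The field $\rho$ is measured from a constant background $\rho_0$, which must exceed its fluctuations. Simulations in [1] suggested that these saturate over accessible times. Adding (1) and (2) shows that the total height $H=h+\rho$ obeys

$$\partial_tH=D\nabla^2H+\lambda'H\nabla H+\eta .$$

This is again of the form (1), and $\rho=H-h$. We consider three cases.

- **The linear model, $\lambda=\lambda'=0$ and $c\ne0$.** The kernels of $H$ and $h$ at time lag $s$ are heat kernels a distance $cs$ apart. Therefore
$$\langle\rho^2\rangle=2\Delta^2\int_0^t\frac{1-e^{-c^2s/8D}}{\sqrt{8\pi Ds}}\,ds\sim\Delta^2\sqrt{2t/\pi D},$$
and there is no saturation.

- **$\lambda\ne0$ and $\lambda'=0$.** The surface is smoothed, and the mobile grains take up the EW roughness. Part (a) and the triangle inequality give $\langle\rho^2\rangle\sim\Delta^2\sqrt{t/2\pi D}$.

- **$\lambda\ne0$ and $\lambda'\ne0$.** The theorem applies to both $h$ and $H$. If $A'$ is the amplitude (5) for $\lambda'$, then
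$$\langle\rho^2\rangle^{1/2}\le\big(\sqrt A+\sqrt{A'}+o(1)\big)\sqrt{\ln(t/t_0)} .$$

In the last case, a background $\rho_0\gg\sqrt{\ln t}$ makes the density at a given point positive with probability tending to one. The linear model needs $\rho_0\gg t^{1/4}$.

## III. Conclusions

The exponents $\alpha=\beta=0$, $z=1$ proposed in [1] describe the instantaneous surface for every $\lambda\ne0$. They hold in every frame, including the frame moving with the flow. The strength $\lambda$ sets the amplitude and the crossover scales, while diffusion affects only the crossover scales.

The proof also explains the Gaussian statistics observed in [7]. Each band of scales contributes an almost independent shift of the height, and a central limit theorem holds in the logarithm of the scale.

The width still diverges, so the pile is smooth only in the sense of its exponents. We do not know $a^*$ in closed form, and we do not claim that the error terms are optimal. Finite systems and unequal diffusion constants in (1)–(2) have not been treated.

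## Appendix A: Polymer estimates

The combination of shear, concentration and order used here adapts ideas from the zero-temperature work [10,12].

On a bounded time interval, $\Psi(\gamma)$ is Gaussian given $\gamma$, with variance $\int|\gamma_r|\,dr$. Hence $e^{\pm\Psi}$ has all moments, and by Jensen's inequality so does $e^{\pm F}$. Also $\Psi(\gamma)-\Psi(\gamma')$ has variance $\int|\gamma_r-\gamma'_r|\,dr$, so Kolmogorov's criterion gives a version of $F$ that is continuous in $(x,y)$.

### 1. Derivatives and proof of (9)

Let $F^\delta$ be $F_{0,s}$ with the noise switched off on $[0,\delta]$. Then $e^{F^\delta}$ is a Gaussian convolution in $x$. Its logarithmic derivative $U^\delta=\partial_xF^\delta$ is continuous in $x$ in $L^p$ and obeys (7). For $\delta\le1/4$ and $\delta'\in\{\delta,2\delta\}$,

$$U^{\delta'}(0,0)=\frac{E_{0\to0}\big[\delta^{-1}\gamma_\delta\,e^{\Psi(\gamma|_{[\delta',s]})}\big]}{E_{0\to0}\big[e^{\Psi(\gamma|_{[\delta',s]})}\big]} .$$

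In every $L^p$, $\gamma_\delta/\delta=O(\delta^{-1/2})$ and $\Psi(\gamma|_{[\delta,2\delta]})=O(\delta^{3/4})$. Hölder's inequality gives $\|U^\delta-U^{2\delta}\|_p\le C\delta^{1/4}$, and by (7) this is uniform in $x$ and $y$.

Since $F^\delta\to F$, the function $F$ is continuously differentiable in $x$ in $L^p$. Moreover $\|U_s(0,0)\|_p$ is locally bounded in $s\geq1$. The same argument with Brownian motion in place of the bridge constructs $u^T$.

We have $\|e^{F_{0,s}(x,y)}\|_p\le p_s(y-x)e^{C(1+|x|+|y|)}$, with $C$ depending on $p$ and $s$. We may therefore differentiate the Chapman–Kolmogorov identity under the integral. This gives (9). It also gives $U_s(0,0)=\overline{U_r(0,X_r)}$ for the pinned polymer and $1\le r\le s$.

### 2. Proof of (10) and (11)

Let $\gamma^{x,y}$ be the straight path from $x$ to $y$, and define $G$ by

$$F_{0,s}(x,y)=\ln p_s(y-x)+\Psi(\gamma^{x,y})+G_{0,s}(x,y).$$

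By shear, $G$ is stationary in $(x,y)\in\mathbb R^2$. By time reversal, its two arguments play the same role. Put $\hat G=G-\mathbb EG$ and $\ell=\ell(s)=\max(1,s)$. For $p\ge2$ and a finite cutoff $s_*$, define

$$\kappa_p=\sup_{0<s\le s_*}\ \ell^{-1}\Big\|\sup_{0\le y\le\ell}|\hat G_{0,s}(0,y)|\Big\|_p .$$

We show that $\kappa_p\le Cp$, with $C$ independent of $s_*$.

*Wandering bounds the fluctuations.* The Maurey–Pisier inequality [16] applies to a smooth function $f$ of a Gaussian vector $\xi$, with values in a normed space. It bounds the $L^p$ norm of $f-\mathbb Ef$ by $\pi/2$ times that of the derivative of $f$ in the direction of an independent copy $\xi'$. We apply it to $y\mapsto F_{0,s}(0,y)$ with the supremum norm, first for finitely many modes and points and then in the limit.

The derivative is $\xi'(k_y)=\iint k_y\xi'$, where

$$k_y(r,w)=\mu_{0\to y}(X_r>w)-\mathbf 1_{w<0}.$$

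For $y<y'$, order gives $0\le k_{y'}-k_y\le1$. Therefore

$$\iint(k_{y'}-k_y)^2\le\mathcal B(y')-\mathcal B(y),\qquad\mathcal B(y)=\int_0^s\mu_{0\to y}(X_r)\,dr .$$

Both $\iint k_0^2$ and $\mathcal B(\ell)-\mathcal B(0)$ are at most

$$\mathcal M=\int_0^s\big[\mu_{0\to0}(|X_r|)+\mu_{0\to\ell}(|X_r|)\big]dr .$$

Given $\xi$, the increments of $\xi'(k_y)$ thus have smaller variance than those of a Brownian motion with clock $\mathcal B(y)$. The Sudakov–Fernique inequality and Gaussian concentration bound the $L^p(\xi')$ norm of $\sup_y|\xi'(k_y)|$ by $C\sqrt{p\mathcal M}$. The term $\Psi(\gamma^{0,y})$ is a Brownian motion in $y$ with variance $s|y|/2$. Hence

$$\kappa_p\le C\sqrt p\,\Big(1+\sup_{s\le s_*}\|\mathcal M/\ell^2\|_p\Big)^{1/2}.\tag{A1}$$

The moment bounds on $e^{\pm\Psi}$ show that the right side is finite.

*Fluctuations bound the wandering.* Under $\mu_{0\to0}$, the law of $X_r$ is proportional to $e^{g(w)}$ times a centred Gaussian law of variance at most $\ell$. Here

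$$g(w)=B(w)+\hat G_{0,r}(0,w)+\hat G_{r,s}(w,0),$$

and $B(w)$ is the value of $\Psi$ on the broken line through $(r,w)$. It is a Brownian motion with variance $s|w|/2$. Put

$$\Theta=1+\sup_w\frac{|g(w)|}{\ell+|w|}.$$

For the two $\hat G$ terms, cut the line into cells of length $\ell(r)$ and $\ell(s-r)$ respectively. Stationarity and $\sum_{k\geq1} k^{-p}\le2$ give $\|\Theta\|_p\le C(\sqrt p+\kappa_p)$.

By Jensen's inequality, the Gaussian mean of $e^g$ is at least $e^{-2\Theta\ell}$. Thus

$$\overline{e^{\Theta|X_r|}}\le2e^{3\Theta\ell+2\Theta^2\ell}\le e^{6\Theta^2\ell}.$$

Since $\Theta\ell\ge1$, Jensen's inequality gives

$$\overline{e^{|X_r|/\ell}}\le e^{6\Theta}.\tag{A2}$$

In particular $\overline{|X_r|}\le6\Theta\ell$. Using shear for $\mu_{0\to\ell}$, we get $\|\mathcal M/\ell^2\|_p\le C(\sqrt p+\kappa_p)$. Then (A1) becomes $\kappa_p^2\le Cp(\sqrt p+\kappa_p)$, and so $\kappa_p\le Cp$.

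It follows that $\Theta$ has an exponential tail, uniformly in $r$ and $s$. By (A2), so does $|X_r|/\ell$. By shear, this is (10) for a single $y$. Order bounds the supremum over $I$ by the tails at its two endpoints, with $K-1$ in place of $K$. This proves (10).

The argument for (A2) also applies to the endpoint $X_T$ of the free polymer, with $g(w)=\Psi(\gamma^{0,w})+\hat G_{0,T}(0,w)$. This proves (11) for $r\ge T$. For $r<T$, apply (10) to the at most $2K+2$ intervals of length $T$ that cover $|X_T|\le KT$.

Finally, $\phi^T(0)-\mathbb EG_{0,T}$ is the logarithm of the Gaussian mean of this $e^g$. Its absolute value is at most $C\Theta^2T$, so

$$\mathbb E\phi^T(0)=\mathbb EF_{0,T}(0,0)+O(T).\tag{A3}$$

### 3. Proof of (12)

Let $X$ be pinned at $(0,0)$ and $(s,0)$. Put $J=\lfloor\log_2s\rfloor$ and $r_j=2^{-j}s$, so that $v_{r_0}=0$ and $1\le r_J<2$.

If $|v_{r_J}|>JK$, there is a first $j$ with $|v_{r_{j+1}}-v_{r_j}|>K$, and for this $j$ we have $|v_{r_j}|\le JK$. Summing (10) over $j$ and over at most $2JK+2$ intervals gives

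$$\mathbb P(|v_{r_J}|>JK)\le CJ^2Ke^{-K/C}\qquad(K\ge1).$$

Hence $\|X_{r_J}\|_p\le C_pm^2$.

By (7), the variables $U_{r_J}(0,k)-k/r_J$, $k\in\mathbb Z$, have uniformly bounded moments. By order, $\sup_y|U_{r_J}(0,y)|/(1+|y|)$ then has bounded moments too. The identity $U_s(0,0)=\overline{U_{r_J}(0,X_{r_J})}$ and the Cauchy–Schwarz inequality give (12).

## Appendix B: The mean free energy

Put $\Phi(T)=\mathbb E\phi^T(0)$. Equation (13) follows from

$$\Phi(T')-\Phi(T)=\tfrac12\int_T^{T'}W^2,\qquad\Phi(T)=T\,[a^*\ln T+O(\sqrt n)].\tag{B1}$$

*The first relation.* This is the usual energy identity of the Burgers equation (see [9]), which we check for white noise. Let $\tilde\phi$ be the copy of $\phi^T$ built from the noise on $[\delta,T+\delta]$, and let $\tilde u$ be its derivative. With $E$ the average over a Brownian motion from $0$,

$$\phi^{T+\delta}(0)-\tilde\phi(0)=\ln Ee^Y,\qquad Y=\Psi(\gamma|_{[0,\delta]})+\int_0^{\gamma_\delta}\tilde u(w)\,dw .$$

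Given $\gamma$, the variable $Y$ is centred. By Appendix A, $Y=\gamma_\delta\tilde u(0)+o(\delta^{1/2})$ in every $L^p$, and $e^{\pm Y}$ has bounded moments. The cumulant expansion gives

$$\ln Ee^Y=EY+\tfrac12\big[EY^2-(EY)^2\big]+O(\delta^{3/2})\quad\text{in }L^1 .$$

So $\Phi(T+\delta)-\Phi(T)=\frac12\delta W^2(T)+o(\delta)$. This increment is $O(\delta)$ locally uniformly in $T\ge1$. Thus $\Phi$ is locally Lipschitz, and the first relation follows.

*The second relation.* We coarse-grain as in [10,11]. Write $T=Ns$, with $N$ a power of two and $1\le s<2$. Let $\gamma$ be the polygon through the points $(is,y_i)$, with $y_0=y_N=0$. Writing $G_i$ for the field $G$ of the $i$-th time slab,

$$e^{F_{0,T}(0,0)}=(2\pi s)^{-N/2}\int\exp\Big[\Psi(\gamma)-\mathcal D(\gamma)+\sum_{i=1}^NG_i(y_{i-1},y_i)\Big]dy_1\cdots dy_{N-1}.\tag{B2}$$

Let the endpoints of the $i$-th segment range over the square $[js,(j+1)s]\times[j's,(j'+1)s]$. Let $\omega_i(j,j')$ be the supremum of $|G_i|$ on this square, plus the oscillation there of $\Psi$ of the segment. Its law does not depend on $i,j,j'$, and different slabs are independent.

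By (8), for $x,y\in[0,s]$,

$$0\le F(x,y)-F(x,0)-F(0,y)+F(0,0)\le F(s,s)-F(s,0)-F(0,s)+F(0,0).$$

So $F$ on the square is controlled by its values on two sides and one corner. The supremum of $|\Psi(\gamma^{x,y})|$ there has Gaussian tails, and $\kappa_p\le Cp$. Hence $\mathbb Ee^{\vartheta\omega_i}\le C$ for some $\vartheta>0$.

Let $\Omega$ be the supremum of $\sum_i[\omega_i(j_{i-1},j_i)-|j_i-j_{i-1}|]$ over integer sequences with $j_0=j_N=0$. Bounding the supremum by a sum gives $\mathbb Ee^{\vartheta\Omega}\le C^N$, so $\mathbb E\Omega\le CN$. For $j_i=\lfloor y_i/s\rfloor$ and $0<\delta\le1/4$,

$$\sum_i\omega_i(j_{i-1},j_i)\le\Omega+\delta\mathcal D(\gamma)+CN/\delta .$$

For an upper bound on (B2), we use this inequality and $\int e^{-\delta\mathcal D}dy\le e^{CN/\delta}$. For a lower bound, we integrate only over the cell containing a given polygon $\gamma$. This cell has volume at least one, and on it $\mathcal D\le(1+\delta)\mathcal D(\gamma)+CN/\delta$. With $\Gamma(\theta)=\mathbb E\max_\gamma(\Psi-\theta\mathcal D)$, we obtain

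$$\Gamma(1+2\delta)-CN/\delta\ \le\ \mathbb EF_{0,T}(0,0)\ \le\ \Gamma(1-2\delta)+CN/\delta .$$

Multiplying $\gamma$ by a constant $k>0$ multiplies $\mathcal D$ by $k^2$, and multiplies $\Psi$ by $k^{1/2}$ in law. Hence $\Gamma(\theta)=\theta^{-1/3}\Gamma(1)$. Rescaling both axes by $s$ and using (4) gives $\Gamma(1)=T[a^*\ln T+O(1)]$. Taking $\delta=1/(4\sqrt n)$ and using (A3) completes the proof of (B1).

## Appendix C: Length and time scales

Put

$$h(x,t)=h_0\,u\Big(\frac{x+ct}{x_0},\frac t{t_0}\Big).$$

The shift by $ct$ removes the constant flow and preserves the law of the noise. In the equation for $u$, the coefficients of $\nabla^2u$, $u\nabla u$ and standard white noise are

$$\frac{Dt_0}{x_0^2},\qquad\frac{\lambda h_0t_0}{x_0},\qquad\frac{\Delta}{|h_0|}\sqrt{\frac{t_0}{x_0}} .$$

Setting these equal to $\frac12$, $1$ and $1$ gives $h_0=(\Delta^2/\lambda)^{1/3}$ and the scales $x_0,t_0$ in (5). The amplitude $2a^*$ in reduced units becomes $A=2a^*h_0^2$.
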